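\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent{\it #1.}\ }{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
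\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vp}{\varphi}

\title{Cohomology of Anosov groups and automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cohomology of discrete groups of infinite covolume by means of
invariant distributions on their limit sets. We
\begin{itemize}
\item show that every cohomology class of an Anosov subgroup of a semisimple
Lie group of any rank is represented by an automorphic form, which in
positive degree has boundary values supported on the limit set,
\item show that this form can be chosen closed and coclosed if the group is
Anosov with respect to at least two simple roots,
\item prove the full Harder--Borel conjecture for convex cocompact groups
acting on any symmetric space of rank one, and
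\item observe that the conjecture is false for general finitely generated
groups.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The central result}\label{central}

On a compact locally symmetric space every cohomology class is represented
by a harmonic automorphic form. The Harder--Borel conjecture predicts that
this remains true without compactness. For congruence groups Franke \cite{Fr}
proved that automorphic forms compute the cohomology. In infinite covolume
the conjecture was proved by Olbrich \cite{Ol} for convex cocompact groups
acting on real hyperbolic space. Following a suggestion of Patterson, he also
represented the cohomology of these groups by invariant distributions on the
limit set. His method needs the meromorphic continuation of Eisenstein series
and a precise knowledge of Poisson transforms of forms, and he left even the
other spaces of rank one open. We know of no later work on the question in
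infinite covolume. In this paper we construct such representatives for all
Anosov groups.

Let $G$ be a connected linear semisimple Lie group with Cartan decomposition
$\fg=\mathfrak k\oplus\fp$, let $X=G/K$ with base point $o$, and let
$\Gamma\subset G$ be discrete and torsion-free. Let $(\pi,F)$ be an
irreducible finite-dimensional representation of $G$, and let $(\vp,V_\vp)$
be any finite-dimensional representation of $\Gamma$. Put $E=F\otimes V_\vp$
and $Y=\Gamma\backslash X$. The complex
$\Omega^*(Y,E)={}^\Gamma(\Omega^*(X)\otimes E)$ computes $H^*(\Gamma,E)$.

We use the conventions of \cite[Subsection 7.3]{Ol}. The action of $G$ on
$\Omega^*(X)\otimes F$ induces an action of the center $\cZ(\fg)$ of the
enveloping algebra on $\Omega^*(Y,E)$. On cohomology, $\cZ(\fg)$ acts by the
infinitesimal character $\chi_F$ of $F$. An admissible scalar product on $F$
and the flat connection given by $\vp$ define a codifferential $\delta$. By
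Kuga's lemma,
\begin{equation}\label{kuga}
\Delta:=d\delta+\delta d=\kappa_F-\Omega_G\ ,
\end{equation}
where $\Omega_G$ is the Casimir operator and $\kappa_F=\chi_F(\Omega_G)$. A
form $\omega$ has \emph{moderate growth} if each $\Delta^k\omega$ is
$O(e^{r\,d(o,\cdot)})$ on $X$ for some $r$. It is \emph{automorphic} if in
addition it has generalized infinitesimal character $\chi_F$. We obtain
complexes
$$\cA^*_{ch}\subset\cA^*\subset\Omega^*_{mg}\subset\Omega^*(Y,E)$$
of coclosed harmonic automorphic forms, automorphic forms, and forms of
moderate growth. The Harder--Borel conjecture, in the form due to Gaillard
and stated in \cite[Conjecture 7.9]{Ol}, says that the inclusions
\begin{equation}\label{HB}
\cA^*_{ch}\subset\cA^*\subset\Omega^*(Y,E)
\end{equation}
are quasi-isomorphisms whenever $\Gamma$ is finitely generated. For
cocompact $\Gamma$ one assumes that $\vp$ is unitary.

Let $\theta$ be a nonempty set of simple restricted roots, and let
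$\mu:G\to\fa^+$ be the Cartan projection. A finitely generated group $\Gamma$
with word length $|\cdot|$ is \emph{$\theta$-Anosov} if there are $c,C>0$ with
$$\alpha(\mu(\gamma))\ge c|\gamma|-C\qquad(\alpha\in\theta,\ \gamma\in\Gamma)\ ,$$
see \cite{La,GW,KLP1,KLP2}. Without loss of generality $\theta$ is stable under
the opposition involution. In rank one the Anosov groups are the convex
cocompact ones. Let $Q=LN$ be the parabolic subgroup whose Levi factor $L$
has the simple roots outside $\theta$, put $K_Q=K\cap Q$, and let
$\Lambda\subset G/Q$ be the limit set.

A finite-dimensional representation $\sigma$ of $Q$ defines a homogeneous
bundle $V(\sigma)$ on $G/Q$. For
$T\in\Hom_{K_Q}(\sigma,\Lambda^p\fp^*\otimes F)$ we have the Poisson transform
\begin{equation}\label{poisson}
C^{-\infty}(G/Q,V(\sigma))\to\Omega^p(X)\otimes F\ ,\qquad
f\mapsto\Big(g\mapsto\int_Kk\cdot Tf(gk)\,dk\Big)\ .
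\end{equation}
We say that a form in $\Omega^p(Y,E)$ is \emph{carried by the limit set} if,
for some $\sigma$ and $T$, it is the Poisson transform of a
$\Gamma$-invariant section of $V(\sigma)\otimes V_\vp$ supported on $\Lambda$.

\begin{theorem}\label{main}
Let $\Gamma\subset G$ be torsion-free and $\theta$-Anosov.
\begin{enumerate}
\item Every class in $H^p(\Gamma,E)$ is represented by an automorphic form.
\item If $\theta$ has at least two elements, then every class is represented
by an automorphic form which is closed and coclosed.
\item For $p\ge1$ the forms in Assertions 1 and 2 can be chosen to be carried
by the limit set.
\end{enumerate}
\end{theorem}

Assertion 2 applies to every Anosov subgroup of $SL(m,\R)$ with $m$ odd, to
projective Anosov subgroups of $SL(m,\R)$ with $m\ge3$, and to Borel Anosov
groups in rank at least two. In particular it covers Hitchin groups in higher
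rank and groups dividing a strictly convex domain. For these groups it gives
a Hodge theorem of the kind Patterson had in mind: harmonic representatives
whose boundary values live on the limit set.

\subsection{The full conjecture}

Theorem \ref{main} concerns surjectivity in cohomology. In rank one we also
obtain injectivity.

\begin{theorem}\label{rankone}
Let $G$ have real rank one, and let $\Gamma$ be torsion-free, convex
cocompact and not cocompact. Then $\Delta$ is surjective on
$\Omega^*_{mg}$, and both inclusions in (\ref{HB}) are quasi-isomorphisms.
\end{theorem}

This includes the Cayley hyperbolic plane and non-unitary $\vp$. The
cocompact case of the conjecture is classical Hodge theory. The surjectivity
of $\Delta$ is the statement singled out in \cite[Subsection 7.3]{Ol} as the
obstacle to a direct proof. Some geometric hypothesis on $\Gamma$ is needed:

\begin{prop}\label{counter}
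There are a discrete free subgroup $\Gamma\subset SO(1,3)_0$ of rank two and
a class in $H^1(\Gamma,\C)$ with no representative of moderate growth.
\end{prop}

We leave two points open in higher rank. We do not prove that the
inclusions (\ref{HB}) are injective in cohomology, and we do not obtain
coclosed representatives when $\theta$ is a single root.

\subsection{The structure of the paper and related work}

The proof of Theorem \ref{main} uses neither Eisenstein series nor a domain
of discontinuity in $G/Q$. Section \ref{flow} introduces a flow on a
homogeneous space $M$ which fibers over $G/Q$. In Section \ref{lift} we lift
each class of positive degree to an invariant closed current on $M$ supported
over $\Lambda$. In Section \ref{res} we continue the Laplace transform of the
flow meromorphically. Its residue at zero replaces the current by one which
transforms in a finite-dimensional representation of $Q$, and such a current
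gives an automorphic form. If $\theta$ has two elements, then there is a
second spectral parameter. We use it in Section \ref{hodge} to divide by the
Laplacian. Theorem \ref{rankone} and Proposition \ref{counter} are proved in
Section \ref{one}, which is independent of the others.

Several ideas come from earlier work. Dang and Rivi\`ere \cite{DR} showed
that the resonant states at zero of an Anosov flow compute de Rham
cohomology, and K\"uster and Weich \cite{KW} related them to harmonic forms on
compact hyperbolic manifolds. The nilpotence of horocyclic derivatives on
resonant states was used by Dyatlov, Faure and Guillarmou \cite{DFG}. Our
norms are modelled on those of Gou\"ezel and Liverani \cite{GL}. The
homogeneous flows attached to Anosov groups are studied by Delarue, Monclair
and Sanders \cite{DMS}. Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW}
construct a resonance spectrum in several variables and continue zeta
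functions and Poincar\'e series. Proposition \ref{mero} is a continuation
result of the same kind, which we prove directly in the form we need.
Proposition \ref{lifting} is related to the description of the homology of
$\partial\Gamma$ by Bestvina and Mess \cite{BM}, and its proof uses symmetric
squares as in \cite{Zi}. Carleman estimates at infinity as in Section
\ref{one} go back to Mazzeo \cite{Ma}. The passage from the solvability of
$\Delta\eta=\omega$ to coclosed representatives is taken from
\cite[Section 2]{Ol}.

\section{The flow attached to an Anosov group}\label{flow}

Until the end of Section \ref{hodge}, $\Gamma$ is torsion-free and
$\theta$-Anosov. We may assume that it is infinite. The letter $C$ denotes
constants which may change from line to line.

The group $\Gamma$ is word hyperbolic, and $\Lambda$ is the image of an
equivariant embedding $\xi:\partial\Gamma\to G/Q$. Let $w_0\in K$ represent
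the longest Weyl group element. Since $\theta$ is symmetric, the opposite
parabolic is $L\bar N=w_0Qw_0^{-1}$. The pairs of opposite flags are the pairs
$(gQ,gw_0Q)$, and no flag is opposite to itself. We use two facts from
\cite{KLP1,KLP2}. The first is the Morse lemma.
\begin{itemize}
\item[(M)] There is a compact set $S_M\subset G$ with the following property.
Let $(\gamma_j)$ be a geodesic ray in $\Gamma$ from $e$ to
$\zeta\in\partial\Gamma$, and let $k\in K$ satisfy $kQ=\xi(\zeta)$. Then
$\gamma_j\in kb_jS_M$ with $b_j\in K_Q\exp(\mu_j)$ and $\mu_j\in\fa^+$.
\item[(D)] If $\gamma_j\to\zeta^+$ and $\gamma_j^{-1}\to\zeta^-$ in
$\Gamma\cup\partial\Gamma$, where $\zeta^\pm\in\partial\Gamma$, then $\gamma_j$
converges to the constant $\xi(\zeta^+)$, locally uniformly on the flags
opposite to $\xi(\zeta^-)$.
\end{itemize}
In (M) we have $\mu_j=\mu(\gamma_j)+O(1)$. Hence, uniformly in the ray,
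\begin{equation}\label{morse}
\alpha(\mu_j)\ge cj-C\quad(\alpha\in\theta)\ ,\qquad|\mu_{j+1}-\mu_j|\le C\ ,
\qquad|\mu_0|\le C\ .
\end{equation}

Consider the character $\psi(l)=\log|\det\Ad(l)_{|\fn}|$ of $L$ and its kernel
$L_0\supset K_Q$. Choose $H\in\fa$ centralized by $L$ with $\psi(H)=1$, and put
$a_t=\exp(tH)$. Then $L=L_0\times\{a_t\}$, and $gL_0\mapsto ga_tL_0$ is a flow on
$M=G/L_0$ which commutes with $G$. We put
$$G_\Lambda=\{g\in G\mid gQ\in\Lambda\}\ ,\qquad M_\Lambda=G_\Lambda/L_0\ .$$
By (\ref{morse}), $\psi(b_j)$ increases linearly in $j$ up to bounded factors,
and its increments are bounded.

\begin{lem}\label{geom}
There are $c_0,c_1>0$ and a compact set $S_0\subset G_\Lambda$ such that the
following holds for every compact $S\subset G_\Lambda$.
\begin{enumerate}
\item There are a compact set $S'\subset L$ and a constant $C$ with the
following property. Let $g,g'\in S$, $\gamma\in\Gamma$ and $b\in L$ satisfy
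$gb=\gamma g'$ and $t:=\psi(b)\ge0$. Then $b\in S'\exp(\mu)S'$ for some
$\mu\in\fa^+$, and
$$|\gamma|+|\mu|\le c_1t+C\ ,\qquad\alpha(\mu)\ge c_0t-C\quad(\alpha\in\theta)\ .$$
\item $Sa_t\subset\Gamma S_0L_0$ for all sufficiently large $t$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Write $gQ=\xi(\zeta)$ and $g'Q=\xi(\zeta')$, so that $\gamma\zeta'=\zeta$. The
Gromov products $(\gamma|\zeta)_e$ and $(\gamma^{-1}|\zeta')_e$ add up to
$|\gamma|+O(1)$. We claim that the smaller one is bounded in terms of $S$.
Otherwise there is a sequence of such data along which $g$, $g'$, $\zeta$,
$\zeta'$ converge, while $\gamma\to\lim\zeta$ and $\gamma^{-1}\to\lim\zeta'$. The
limit of $g'w_0Q$ is opposite to $\xi(\lim\zeta')$. By (D), the flags
$\gamma g'w_0Q=gw_0Q$ converge to $\lim gQ$. This is impossible, because
$\lim gw_0Q$ is opposite to $\lim gQ$.

So $\gamma$ is at bounded distance from a ray from $e$ to $\zeta$, or
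$\gamma^{-1}$ is at bounded distance from a ray from $e$ to $\zeta'$. In the
first case write $g=kq$ with $k\in K$ and $q\in Q$. By (M) we have
$\gamma=kb_jg_0$ with $g_0$ bounded and $j=|\gamma|+O(1)$. Thus
$b_j^{-1}qb=g_0g'$ is a bounded element of $Q$. Projecting to $L$ we get
$b\in S'b_jS'$ for a compact set $S'\subset L$. Now $t=\psi(b_j)+O(1)$, and the
estimates follow from (\ref{morse}). In the second case the same argument
gives $b^{-1}\in S'b_jS'$. Since $t\ge0$, the index $j$ is then bounded. Hence
$\gamma$, $b$ and $t$ are bounded, and we may take $\mu=0$.

2. Write $g\in S$ as $kxl$ with $k\in K$ and bounded elements $x\in N$,
$l\in L$. With the notation of (M),
$$g\,l^{-1}b_j=kb_j\,(b_j^{-1}xb_j)\in\gamma_jS_M^{-1}(b_j^{-1}xb_j)\ .$$
By (\ref{morse}), $b_j^{-1}xb_j\to1$ uniformly for $g\in S$. For large $t$
there is a large $j$ such that $|\psi(l^{-1}b_j)-t|$ is bounded by a constant
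independent of $S$. The assertion follows.
\end{proof}

Every root in $\fn$ dominates some $\alpha\in\theta$ on $\fa^+$. The elements
$b$ in Assertion 1 therefore satisfy
\begin{equation}\label{contract}
\|\Ad(b)_{|\bar\fn}\|+\|\Ad(b^{-1})_{|\fn}\|\le Ce^{-c_0t}\ .
\end{equation}

The case $t=0$ shows that $\Gamma$ acts properly on the closed set
$M_\Lambda$. It need not act properly on $M$. We will only multiply
distributions supported on $M_\Lambda$, so it suffices to work with germs of
smooth functions along $M_\Lambda$. By properness there is such a germ $\chi$
whose translates are locally finite on $M_\Lambda$ and satisfy
\begin{equation}\label{partition}
\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}\,\cdot)=1\ .
\end{equation}
Cutting off, we obtain $\chi_0\in C_c^\infty(M)$ which satisfies
(\ref{partition}) as a germ along $\Gamma S_0L_0/L_0$. We fix a compact set
$S_1\subset G$ with $\supp\chi_0\subset S_1L_0/L_0$. The orbits of $\bar N$ are
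closed in $G/L$, the space of pairs of opposite flags. Hence there is a
ball $B_1\subset\bar\fn$ centered at $0$ which contains the supports of all
functions $Z\mapsto\chi_0(g\exp Z)$, $g\in S_1$.

\section{Lifting cohomology to the limit set}\label{lift}

Let $R$ be a contractible Rips complex of $\Gamma$, and let $C_*$ be its
complex of finite chains. For a bounded complex $W_*$ of $\Gamma$-modules,
with $W_j$ placed in degree $-j$, let $\HH^*(W_*)$ be the cohomology of the
total complex of $\Hom_\Gamma(C_*,W_*\otimes E)$. This functor preserves
quasi-isomorphisms and turns short exact sequences into long ones. In
particular $\HH^p(C_*)=\HH^p(\C)=H^p(\Gamma,E)$.

Let $\cD_j(\Lambda)$ be the space of $j$-dimensional currents on $G/Q$
supported on $\Lambda$. Evaluation of $0$-dimensional currents on the function
$1$ is a chain map $\varepsilon:\cD_*(\Lambda)\to\C$.

\begin{prop}\label{lifting}
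For $p\ge1$ the map $\varepsilon:\HH^p(\cD_*(\Lambda))\to H^p(\Gamma,E)$ is
surjective.
\end{prop}
\begin{proof}
Let $C_*^{mg}$ be the complex of infinite chains on $R$ whose coefficients
grow at most exponentially in the distance from $e$. We first show that
\begin{equation}\label{van}
\HH^p(C_*^{mg})=0\qquad(p\ge1)\ .
\end{equation}
For fixed $j$, the complex $\Hom_\Gamma(C_*,C_j^{mg}\otimes E)$ is a finite sum
of copies of the complex of $E$-valued cochains on $R$ of exponential growth.
The usual proof that $R$ is contractible \cite[III.$\Gamma$.3.23]{BH} moves one
vertex at a time towards $e$. It gives a chain contraction which sends a
simplex at distance $r$ from $e$ to a sum of $O(r+1)$ simplices at distance
at most $r+C$ from $e$. Its transpose preserves exponential growth. So these
cochain complexes are exact in positive degrees, and (\ref{van}) follows.

Next we map $R$ to a projective space. Let $V$ be an irreducible real
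representation of $G$ whose highest weight space is a line with stabilizer
$Q$. Choose a $K$-invariant scalar product on $V$ for which $\fa$ acts
symmetrically. Let $P$ be the projective space of symmetric endomorphisms of
$V$, with the action $g[A]=[gAg^T]$. We embed $G/Q$ in $P$ by sending a line
to the orthogonal projection onto it. We send a simplex
$(\gamma_0,\dots,\gamma_j)$ of $R$ to the simplex
$$\Big\{\big[\textstyle\sum_it_i\gamma_i\gamma_i^T\big]\ \Big|\ t_i\ge0,\ \sum_it_i=1\Big\}\subset P\ .$$
This defines an equivariant chain map $\iota$ from $C_*$ to the complex
$\cD_*(P)$ of all currents on $P$. It is compatible with the augmentations.

These simplices have bounded mass, since they are affine simplices in the
compact set of positive semidefinite endomorphisms of trace one. Moreover
$\gamma_0$ lies at bounded distance from a geodesic ray issuing from $e$. By
(M), every point of the simplex has the form $[kb_iAb_i^Tk^T]$, where
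$kQ\in\Lambda$, $i=|\gamma_0|+O(1)$, and $A$ lies in a fixed compact set of
positive definite endomorphisms. By (\ref{morse}) this point is within
$Ce^{-c|\gamma_0|}$ of $kQ$.

Let $\cD_*(\Lambda,P)$ be the complex of currents on $P$ supported on
$\Lambda$. By the Hahn--Banach theorem and \cite[Theorem 2.3.3]{Ho}, the
quotient $\cD_*(P)/\cD_*(\Lambda,P)$ is dual to the space of smooth forms
vanishing to infinite order on $\Lambda$. By the last paragraph, the integral
of such a form over a chain in $C_*^{mg}$ converges absolutely and defines a
continuous functional. We obtain a commutative square of equivariant chain
maps
$$\begin{array}{ccc}
C_*&\longrightarrow&C_*^{mg}\\
\downarrow&&\downarrow\\
\cD_*(P)&\longrightarrow&\cD_*(P)/\cD_*(\Lambda,P)\ .
\end{array}$$
Let $x\in H^p(\Gamma,E)=\HH^p(C_*)$. By (\ref{van}), $\iota(x)$ maps to zero in
the cohomology of the quotient. So it comes from $\HH^p(\cD_*(\Lambda,P))$,
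and the augmentation of a preimage is $x$.

It remains to see that the equivariant inclusion
$\cD_*(\Lambda)\subset\cD_*(\Lambda,P)$ is a quasi-isomorphism. Let $J$ be a
smooth deformation retraction of a tubular neighbourhood onto $G/Q$. It fixes
$G/Q$ pointwise. Hence the chain homotopy $T\mapsto J_*([0,1]\times T)$
preserves the property of being supported on $\Lambda$. This proves the
claim.
\end{proof}

We now pass from $G/Q$ to $M$. Elements of the enveloping algebra act on
distributions on $G$ by right derivatives. For a vector-valued distribution
$u$ on $G$ and $f\in C_c^\infty(\bar\fn)$ we consider the distribution
$$g\mapsto\langle u,f\rangle_g=\int_{\bar\fn}f(Z)\,u(g\exp Z)\,dZ\ .$$
Suppose that it is a continuous function for all $f$. For a compact set
$S\subset G$ and a ball $B\subset\bar\fn$ we put
$$|u|_{m,S,B}=\sup\{|\langle u,f\rangle_g|\mid g\in S,\ f\in C_c^\infty(B),\ \|f\|_{C^m}\le1\}\ .$$
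These seminorms control $u$ as a distribution on the interior of $S$, as one
sees in the local coordinates $(q,Z)\mapsto gq\exp Z$, $q\in Q$.

Let $\tau$ be a finite-dimensional representation of $L$. Let $\cT_m(\tau)$ be
the space of distributions $u$ on $G$ with values in $\tau\otimes V_\vp$ such
that
\begin{itemize}
\item $\supp u\subset G_\Lambda$, and $u(gl)=\tau(l)^{-1}u(g)$ for $l\in L_0$;
\item for every $D$ in the enveloping algebra of $\fq$, the functions
$\langle Du,f\rangle_g$ are continuous in $g$ and all $|Du|_{m,S,B}$ are
finite.
\end{itemize}
Thus $u$ is smooth along the cosets of $Q$ and has order $m$ transversally. We
put $\cT(\tau)=\bigcup_m\cT_m(\tau)$. The group $\Gamma$ acts by left
translation tensored with $\vp$. The space $\cT_m(\tau)$ is stable under
multiplication by smooth functions on $M$ and under locally finite sums. The
derivative along a left-invariant vector field raises $m$ by at most one.

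Let $n=\dim G/Q$, let $\mathrm{or}$ be the orientation character of $G/Q$, and
put
$$\tau^k=\Lambda^k(\fg/\fl_0)^*\otimes\mathrm{or}\otimes F\ .$$
The spaces $\cT(\tau^k)$ form a subcomplex of the twisted de Rham complex of
$E$-valued currents on $M$. It contains the pull-back of
$\cD_{n-k}(\Lambda)\otimes E$.

A current on $M$ can be pulled back to $G/K_Q=X\times G/Q$ and then integrated
over $G/Q$. This gives a $G$-equivariant chain map $\cP$ of degree $-n$ to the
currents on $X$. In terms of functions on $G$ it is
\begin{equation}\label{P}
\cP u(g)=\int_Kk\cdot Tu(gk)\,dk\ ,
\end{equation}
with a fixed $T\in\Hom_{K_Q}(\tau^{n+p},\Lambda^p\fp^*\otimes F)$. This formula
makes sense for all $K_Q$-equivariant distributions $u$. We identify the
cohomology of $E$-valued currents on $Y$ with $H^*(\Gamma,E)$.

\begin{kor}\label{current}
For $p\ge1$, every class in $H^p(\Gamma,E)$ is represented by $\cP u$ for some
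closed $u\in{}^\Gamma\cT(\tau^{n+p})$.
\end{kor}
\begin{proof}
The modules $\cT_m(\tau^k)$ are $\Gamma$-acyclic. Indeed, by
(\ref{partition}), sending a homogeneous cochain $f$ to
$\sum_\gamma\chi(\gamma^{-1}\,\cdot)f(\gamma,\dots)$ is a contracting homotopy.
The cohomology of $\Gamma$ commutes with direct limits, so $\cT(\tau^k)$ is
acyclic too. Hence the hypercohomology of $\cT(\tau^*)$ is the cohomology of
its invariants. The same holds for the currents on $X$.

The composition of the pull-back from $G/Q$ with $\cP$ vanishes on
$\cD_j(\Lambda)$ for $j>0$, for reasons of degree. On $\cD_0(\Lambda)$ it is
$\varepsilon$, followed by the inclusion of the constants. Now apply
Proposition \ref{lifting}.
\end{proof}

\section{The resolvent of the flow}\label{res}

We fix $\tau$ and a continuous character $\nu:L\to\R$, and we put
$\tau_z=\tau\otimes e^{z\nu}$ for $z\in\C$. The flow acts on $\cT_m(\tau_z)$ by
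$$(U_tu)(g)=\tau_z(a_t)u(ga_t)\ .$$
Its generator is $\Theta=H+\tau_z(H)$. On $\cT(\tau^k)$ the operator $U_t$ is
the pull-back by the flow, and $\Theta$ is the Lie derivative. The derivative
in the directions of $\fn$ is an operator
$$\nabla:\cT_m(\tau_z)\to\cT_m(\tau_z\otimes\fn^*)$$
which commutes with $U_t$. We abbreviate $|u|_m=|u|_{m,S_1,B_1}$.

\begin{lem}\label{LY}
There is a constant $c_2$ with the following property. Put
$\kappa(z)=c_2(1+|\Ree z|)$. For all $S$ and $B$ there is $t_0$ such that for
$t\ge t_0$, $m\ge1$, $j\ge0$ and $u\in{}^\Gamma\cT_m(\tau_z)$
$$|\nabla^jU_tu|_{m,S,B}\le Ce^{(\kappa(z)-c_0j)t}
\big(e^{-c_0mt}|\nabla^ju|_m+|\nabla^ju|_{m+1}\big)\ .$$
The constant $C$ is independent of $t$ and $u$, and locally uniform in $z$.
\end{lem}
\begin{proof}
Put $v=\nabla^ju$ and $\tau'=\tau_z\otimes(\fn^*)^{\otimes j}$. Let $g\in S$ and
$f\in C_c^\infty(B)$ with $\|f\|_{C^m}\le1$. For $t\ge t_0$ the compact set
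$g\exp(\supp f)a_t\cap G_\Lambda$ lies in $\Gamma S_0L_0$, by Lemma \ref{geom}.
We may therefore insert the partition of unity given by $\chi_0$:
$$\langle U_tv,f\rangle_g=\sum_\gamma\int f(Z)\,\chi_0(\gamma^{-1}g\exp(Z)a_t)\,
\tau'(a_t)v(g\exp(Z)a_t)\,dZ\ .$$
For every $\gamma$ which contributes there are $Z_\gamma\in\supp f$,
$g_\gamma\in S_1\cap G_\Lambda$ and $l\in L_0$ with
$g\exp(Z_\gamma)a_t=\gamma g_\gamma l$. Put $b=a_tl^{-1}$. Then
$g\exp(Z_\gamma)b=\gamma g_\gamma$ and $\psi(b)=t$, so Lemma \ref{geom} applies
to $\gamma$ and $b$. We substitute
$$\exp Z=\exp(Z_\gamma)\exp(\Ad(b)Z')\ .$$
Then $g\exp(Z)a_t=\gamma g_\gamma\exp(Z')l$ and $dZ=e^{-t}dZ'$. By the
equivariance of $v$, the term belonging to $\gamma$ is
\begin{equation}\label{term}
e^{-t}\,(\tau'(b)\otimes\vp(\gamma))\,
\big\langle v,\ f_\gamma\cdot\chi_0(g_\gamma\exp\,\cdot)\big\rangle_{g_\gamma}\ ,
\qquad f_\gamma(Z')=f(Z)\ .
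\end{equation}

By (\ref{contract}), the derivatives of $f_\gamma$ of order $i\le m$ are
bounded by $Ce^{-c_0it}$ on $B_1$. So $f_\gamma$ is the sum of its Taylor
polynomial of degree $m-1$, which has bounded coefficients, and of a remainder
with $C^m(B_1)$-norm at most $Ce^{-c_0mt}$. Hence the pairing in (\ref{term})
is bounded by $C(|v|_{m+1}+e^{-c_0mt}|v|_m)$.

Since $|\gamma|\le c_1t+C$, the number of terms and the norms
$\|\vp(\gamma)\|$ grow at most exponentially in $t$, at a rate which depends
only on $\Gamma$ and $\vp$. By Lemma \ref{geom} and (\ref{contract}) we have
$\|\tau'(b)\|\le Ce^{(c_3(1+|\Ree z|)-c_0j)t}$, where $c_3$ depends only on
$\Gamma$, $\tau$ and $\nu$. Summing over $\gamma$ proves the lemma.
\end{proof}

Extend $\nu$ to $Q$, and put $h_0(kq)=e^{-\nu(q)}$ for $k\in K$, $q\in Q$. Then
$h=\sum_\gamma(\chi h_0)(\gamma^{-1}\,\cdot)$ is a positive
$\Gamma$-invariant germ along $G_\Lambda$. Multiplication by $h^z$ maps
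${}^\Gamma\cT_m(\tau)$ bijectively onto ${}^\Gamma\cT_m(\tau_z)$.

\begin{prop}\label{mero}
Let $u\in{}^\Gamma\cT(\tau)$. The integral
$$\cR(z,s)=\int_0^\infty e^{-st}\,U_t(h^zu)\,dt\ ,\qquad\Ree s>\kappa(z)\ ,$$
has a meromorphic continuation to $\C^2$ with values in the distributions on
$G$. More precisely, near each point there is a holomorphic function
$p(z,s)$, not identically zero on any line $z=\mathrm{const}$, such that
$p\cR$ is holomorphic. Moreover, $\nabla^j\cR$ is holomorphic for
$\Ree s>\kappa(z)-c_0j$.
\end{prop}
\begin{proof}
The convergence and the last assertion follow from Lemma \ref{LY}. Fix
$\rho>0$ and consider the domain
$$O=\{|z|<\rho,\ |\Imm s|<\rho,\ \Ree s>-\rho\}\ .$$
Choose $m$ such that $u\in\cT_m(\tau)$ and $c_0m>\kappa(z)+\rho+1$ on $O$. Let
$S_2$ be a compact neighbourhood of $S_1$. On ${}^\Gamma\cT_m(\tau)$ we define
two seminorms,
$$\|v\|=\sum_{j\le m}\big(|\nabla^jv|_{m,S_2,B_1}+|\Theta\nabla^jv|_{m,S_2,B_1}\big)\ ,
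\qquad\|v\|_w=\sum_{j<m}|\nabla^jv|_{m+1}\ .$$
Let $\cB$ be the Hausdorff completion with respect to $\|\cdot\|$.

We claim that the unit ball of $\cB$ is totally bounded for $\|\cdot\|_w$. The
derivative of $g\mapsto\langle\nabla^jv,f\rangle_g$ in the direction
$A\in\fg$ is
$$\int f(Z)\,\big((\Ad(\exp Z)^{-1}A)\nabla^jv\big)(g\exp Z)\,dZ\ .$$
We decompose $\Ad(\exp Z)^{-1}A$ according to
$\fg=\bar\fn\oplus\fl_0\oplus\R H\oplus\fn$. The coefficients are polynomials
in $Z$. The first component is integrated by parts, and the second acts
algebraically. So for $j<m$ the derivative is bounded on $S_2$ by
$C\|f\|_{C^{m+1}}\|v\|$. The test functions of $C^{m+1}$-norm at most one are
totally bounded in $C^m$. The claim follows from the Arzel\`a--Ascoli theorem.

Choose $\beta\in C_c^\infty(0,1)$ with $\beta\ge0$ and $\int\beta=1$. For large
$T$ put
$$I_s=\int\beta(t-T)e^{-st}U_t\,dt\ ,\qquad\cL_{z,s}=h^{-z}I_sh^z\ .$$
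Multiplication by $h^{\pm z}$ is bounded for both seminorms. Applying $\Theta$
to $I_s$ amounts to differentiating $\beta(t-T)e^{-st}$. We use Lemma
\ref{LY}, and for $j=m$ also the inequality $|\cdot|_{m+1}\le|\cdot|_m$. This
gives
\begin{equation}\label{DF}
\|\cL_{z,s}v\|\le C(1+|s|)\,e^{(\kappa(z)-\Ree s)T}
\big(e^{-c_0mT}\|v\|+\|v\|_w\big)
\end{equation}
on $O$, with $C$ independent of $T$. Thus $\cL_{z,s}$ is a holomorphic family
of bounded operators on $\cB$. We fix $T$ so large that the coefficient of
$\|v\|$ in (\ref{DF}) is at most $1/2$ on $O$. Then
$$\|v\|\le2\|(1-\cL_{z,s})v\|+C\|v\|_w\ .$$
By the claim, $1-\cL_{z,s}$ has finite-dimensional kernel and closed range.
By (\ref{DF}) it is invertible for each $z$ when $s$ is real and large. Hence
it is Fredholm of index zero on the connected set $O$. Locally its inversion
reduces to that of a square matrix of holomorphic functions. So
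$(1-\cL_{z,s})^{-1}$ is meromorphic on $O$, with denominators of the required
kind.

Finally put
$$A_s=\int_0^\infty\Big(1-\int_0^t\beta(t'-T)\,dt'\Big)e^{-st}U_t\,dt\ .$$
This is an integral over a bounded interval, and
$\int_0^\infty e^{-st}U_t\,dt=A_s+\big(\int_0^\infty e^{-st}U_t\,dt\big)I_s$.
Iterating, we get for large real $s$ and any $k_0$
$$\cR(z,s)=\sum_{k<k_0}A_sI_s^k(h^zu)+A_sI_s^{k_0}h^z(1-\cL_{z,s})^{-1}u\ .$$
The finite sum is entire. The operator $A_sI_s^{k_0}$ involves $U_t$ only for
$t\ge k_0T$. Given a relatively compact open subset of $G$, Lemma \ref{LY}
shows that for large $k_0$ the operators $A_sI_s^{k_0}h^z$ form a holomorphic
family of continuous maps from $\cB$ to the distributions on this subset.
This gives the continuation to $O$, with denominators independent of the
subset. As $\rho$ was arbitrary, the proof is complete.
\end{proof}

By analytic continuation, $\cR(z,s)$ is $\Gamma$-invariant, supported in
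$G_\Lambda$, and $L_0$-equivariant with respect to $\tau_z$. It satisfies
\begin{equation}\label{resolvent}
(s-\Theta)\cR(z,s)=h^zu\ .
\end{equation}
Choose a small $\epsilon>0$ such that $\cR$ is holomorphic at the points
$(0,s)$ with $0<|s|\le\epsilon$. For small $z$ define
\begin{equation}\label{v}
v(z)=\frac1{2\pi i}\oint_{|s|=\epsilon}\cR(z,s)\,ds\ .
\end{equation}
This is holomorphic in $z$. We call a distribution on $G$
\emph{$Q$-finite} if its right translates under $Q$ span a finite-dimensional
space.

\begin{kor}\label{finite}
Let $p(z,s)$ be a Weierstrass polynomial in $s$ such that $p\cR$ is
holomorphic near $(0,0)$. There is $j_0$ such that for small $z$
$$p(z,\Theta)v(z)=0\ ,\qquad\nabla^{j_0}v(z)=0\ .$$
In particular $v(z)$ is $Q$-finite.
\end{kor}
\begin{proof}
By (\ref{resolvent}), applying $\Theta$ under the integral (\ref{v}) amounts
to multiplying by $s$. So $p(z,\Theta)v(z)$ is the integral of the holomorphic
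function $p\cR$. For large $j_0$ the function $\nabla^{j_0}\cR$ is
holomorphic on the region in question as well. Thus $v(z)$ is finite under
$\{a_t\}$, polynomial along $N$, and equivariant under $L_0$. Hence it is
$Q$-finite.
\end{proof}

\section{Automorphic and harmonic representatives}\label{hodge}

We begin with some remarks on Poisson transforms. A $Q$-finite distribution
$w$ is obtained from a distribution section of a homogeneous bundle
$V(\sigma)$ by a linear map on the fiber. The section is
$g\mapsto(q\mapsto w(gq))$. Suppose that $w$ is also $K_Q$-equivariant,
$\Gamma$-invariant and supported in $G_\Lambda$. Then (\ref{P}) is a special
case of (\ref{poisson}), so $\cP w$ is carried by the limit set.

A form carried by the limit set is smooth and has moderate growth, since its
components are matrix coefficients of a distribution vector with $K$-finite
vectors. It is $\cZ(\fg)$-finite, as one sees from a composition series of
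$\sigma$. By Frobenius reciprocity, the composition of a Poisson transform
with an invariant differential operator is again a Poisson transform. So the
forms carried by the limit set are stable under $d$, $\delta$ and $\cZ(\fg)$.

Let $\omega$ be a closed form carried by the limit set. Its component with
generalized infinitesimal character $\chi_F$ is automorphic and carried by
the limit set. It is cohomologous to $\omega$, because $\cZ(\fg)$ acts on
cohomology by $\chi_F$. It is coclosed if $\omega$ is. In degree zero, the
cohomology consists of constant sections, which are automorphic and
coclosed. So for Theorem \ref{main} it suffices to find, for $p\ge1$,
representatives carried by the limit set, which for Assertion 2 must be
coclosed.

\begin{proof}[Proof of Theorem \ref{main}, Assertions 1 and 3]
Given a class of degree $p\ge1$, choose $u$ as in Corollary \ref{current}.
Apply Section \ref{res} with $\tau=\tau^{n+p}$ and any $\nu$. Write
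$\cR(0,s)=\sum_ks^k\cR_k$ near $s=0$, so that $\cR_{-1}=v(0)$. The operator $d$
commutes with $U_t$, so all $\cR_k$ are closed invariant currents. Let
$i_\Theta$ be the contraction with the vector field of the flow. The constant
term of (\ref{resolvent}) gives
$$u=v(0)-\Theta\cR_0=v(0)-d\,i_\Theta\cR_0\ .$$
Hence $\omega=\cP v(0)$ represents the given class. By Corollary \ref{finite}
it is carried by the limit set.
\end{proof}

The space of continuous characters $L\to\R$ has dimension $|\theta|$. From now
on we assume $|\theta|\ge2$, and we take $\nu$ linearly independent of $\psi$.

\begin{prop}\label{divide}
For every $\lambda\in\C$ there is a $Q$-finite, $K_Q$-equivariant,
$\Gamma$-invariant distribution $w$, supported in $G_\Lambda$, with
$(\Omega_G-\lambda)w=v(0)$.
\end{prop}
\begin{proof}
We first find a polynomial equation for $\Omega_G$ on $v(z)$. Write
$$\Omega_G=\Omega_L+A+2\sum_i\bar Z_iZ_i\ ,$$
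where $\Omega_L$ is the Casimir operator of $\fl$, the element $A$ is central in
$\fl$, and $Z_i\in\fn$, $\bar Z_i\in\bar\fn$ are dual bases. On distributions
annihilated by $\nabla$ it acts as $\Omega_L+A$.

Let $\sigma$ be an irreducible representation of $\fl_\C$. On distributions
which are $\fl_0$-equivariant with respect to $\sigma\otimes e^{z\nu}$, an
element $Z\in\fl$ acts by
$$-\sigma(Z)-z\nu(Z)+\psi(Z)\Theta\ .$$
So $\Omega_L+A$ acts on them as $c_\sigma(z,\Theta)$, for a polynomial of the
form
\begin{equation}\label{conic}
c_\sigma(z,s)=\langle s\psi-z\nu,s\psi-z\nu\rangle+\text{terms of degree at most one}\ .
\end{equation}
The operators $\Omega_G$, $\Theta$ and $\nabla$ commute, and
$\nabla^{j_0}v(z)=0$. We use composition series of the representations
$\tau\otimes(\fn^*)^{\otimes j}$ for $j=j_0-1,\dots,0$ in turn. This gives a
finite product
$$P(x;z,s)=\prod_\sigma(x-c_\sigma(z,s))\qquad\text{with}\qquad
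P(\Omega_G;z,\Theta)v(z)=0\ .$$

Next we show that $\cR$ has no pole along any irreducible component of the
curve $P(\lambda;z,s)=0$. Since $\psi$ and $\nu$ are independent, the quadratic
part of (\ref{conic}) is positive definite on $\R^2$. So every component has
a branch at infinity of the form $s=az+O(1)$ with $a\notin\R$. Let $z$ tend
to infinity along the imaginary axis, in the direction in which
$\Ree(az)\to+\infty$. Then $\kappa(z)$ stays constant, and the branch enters
the region $\Ree s>\kappa(z)$, where $\cR$ is holomorphic. Therefore, for every
test function, the polar divisor of the corresponding scalar meromorphic
function on $\C^2$ does not contain this component.

Take a Weierstrass polynomial $p$ as in Corollary \ref{finite}. By what we
have just seen, $p\cR$ remains holomorphic if we remove from $p$ all
irreducible factors which divide $P(\lambda;z,s)$ near $(0,0)$. After this,
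the resultant of $p(z,s)$ and $P(\lambda;z,s)$ with respect to $s$ is a
non-zero germ of a holomorphic function of $z$. Hence there are $k\ge0$ and a
polynomial $r(z,s)$ in $s$, with coefficients holomorphic near $z=0$, such
that
$$r(z,s)P(\lambda;z,s)\equiv z^k\pmod{p(z,s)}\ .$$
Write $P(x;z,s)-P(\lambda;z,s)=(x-\lambda)P_1(x;z,s)$, and put
$$w(z)=-r(z,\Theta)P_1(\Omega_G;z,\Theta)v(z)\ .$$
Since $p(z,\Theta)v(z)=0$, we get
$$(\Omega_G-\lambda)w(z)=r(z,\Theta)P(\lambda;z,\Theta)v(z)=z^kv(z)\ .$$
Let $w$ be the coefficient of $z^k$ in the Taylor series of $w(z)$. The
operator $\Omega_G$ does not depend on $z$, so $(\Omega_G-\lambda)w=v(0)$.

The distribution $w$ is $\Gamma$-invariant and supported in $G_\Lambda$. It is
$K_Q$-equivariant because $\nu$ vanishes on $K_Q$. The family $w(z)$ is
$L_0$-equivariant with respect to $\tau_z$ and satisfies both equations of
Corollary \ref{finite}. Differentiating these three relations in $z$ shows
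that $w$ is $Q$-finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Assertion 2]
Let $\omega=\cP v(0)$ be the representative constructed above. Take $w$ as in
Proposition \ref{divide} with $\lambda=\kappa_F$, and put $\eta=-\cP w$. This
form is carried by the limit set. Since $\cP$ commutes with $G$, it commutes
with $\Omega_G$, and (\ref{kuga}) gives $\Delta\eta=\omega$. The form
$$\omega-d\delta\eta=\delta d\eta$$
is closed, coclosed, cohomologous to $\omega$, and carried by the limit set.
\end{proof}

\section{The Harder--Borel conjecture in rank one}\label{one}

Let $G$ and $\Gamma$ be as in Theorem \ref{rankone}. We normalize the
curvature of $X$ to be at most $-1$. Let $X_0\subset X$ be a nonempty closed
convex set on which $\Gamma$ acts cocompactly. Let $\varrho$ be the convolution
of $d(\cdot,X_0)$ with a smooth compactly supported $K$-biinvariant
probability density. Then $\varrho$ is a proper function on $Y$, and its
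derivatives of positive order are bounded.

Seen from a distant point, $X_0$ has small visual diameter. On balls of fixed
radius around such points, $d(\cdot,X_0)$ is therefore uniformly close to a
Busemann function plus a constant. Convolution changes a Busemann function
only by a constant. So, up to constants, $\varrho$ approaches the Busemann
functions in the $C^\infty$-topology on such balls. Hence there is $r_0$ such
that on $\{\varrho\ge r_0\}$ we have $|\nabla\varrho|\ge1/2$ and
\begin{equation}\label{convex}
\Hess\varrho(\xi,\xi)+\Hess\varrho(\nabla\varrho,\nabla\varrho)\ge1/2
\qquad\text{for }\xi\perp\nabla\varrho\ ,\ |\xi|=|\nabla\varrho|\ .
\end{equation}
In this section $\nabla$ denotes the gradient or the covariant derivative.

We equip the flat bundle defined by $\vp$ with the metric
$$|v|_x^2=\sum_{\gamma\in\Gamma}e^{-C\sqrt{1+d(x,\gamma o)^2}}\,|\vp(\gamma)^{-1}v|^2\ ,$$
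where $C$ is large. In flat frames normalized at a point, this metric has
uniformly bounded derivatives near that point. By elliptic estimates, a form
has moderate growth if and only if each of its covariant derivatives is
$O(e^{r\varrho})$ for some $r$.

\begin{prop}\label{onto}
The operator $\Delta:\Omega^p_{mg}\to\Omega^p_{mg}$ is surjective.
\end{prop}
\begin{proof}
Let $D$ be the transpose of $\Delta$, acting on the dual bundle. It has real
analytic coefficients, and it is the Laplacian up to terms of order at most
one with uniformly bounded coefficients. Condition (\ref{convex}) is
H\"ormander's pseudoconvexity condition for the Laplacian. By
\cite[Theorem 28.2.3]{Ho} it gives, for large $r$, the Carleman estimate
\begin{equation}\label{carleman}
r^{3/2}\|e^{r\varrho}u\|+r^{1/2}\|e^{r\varrho}\nabla u\|\le C\|e^{r\varrho}Du\|
\end{equation}
in $L^2$-norms, for $u$ supported in a small ball in $\{\varrho>r_0\}$. The
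constants are uniform, since the weights on such balls form a precompact
family modulo constants. Errors of order at most one are absorbed by the left
hand side. This applies to the lower order terms of $D$, and also to the
commutators with a uniform partition of unity. So (\ref{carleman}) holds for
all $u$ supported in $\{\varrho>r_0\}$ with $e^{r\varrho}u$ and $e^{r\varrho}Du$
square integrable.

Cutting off and using interior elliptic estimates, we obtain without any
condition on the support
\begin{equation}\label{semi}
\|e^{r\varrho}u\|\le C_r\big(\|e^{r\varrho}Du\|+\|u\|_{L^2(\varrho\le r_0+2)}\big)\ .
\end{equation}
By Rellich's lemma, the kernel $N_r$ of $D$ in $e^{-r\varrho}L^2$ is
finite-dimensional. The spaces $N_r$ decrease with $r$, so they stabilize. Let
$u$ belong to all of them. Multiply $u$ by a cutoff which vanishes near
$\{\varrho\le r_0\}$ and equals one on $\{\varrho\ge r_0+1\}$, apply
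(\ref{carleman}), and let $r\to\infty$. This shows that $u=0$ on
$\{\varrho>r_0+1\}$. This set is nonempty and $u$ is analytic, so $u=0$.

Thus $N_r=0$ for large $r$. By the usual compactness argument, the last term
in (\ref{semi}) can then be dropped. By the Hahn--Banach theorem, for every
$\omega\in e^{r\varrho}L^2$ there is $\eta\in e^{r\varrho}L^2$ with
$\Delta\eta=\omega$. A form $\omega$ of moderate growth lies in
$e^{r\varrho}L^2$ for large $r$. By elliptic estimates the solution $\eta$ has
moderate growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankone}]
We first compare $\Omega^*_{mg}$ with $\Omega^*(Y,E)$. Choose a vector field
with bounded derivatives which vanishes on $\{\varrho\le r_0\}$, does not
increase $\varrho$, and equals $-\nabla\varrho/|\nabla\varrho|^2$ on
$\{\varrho\ge r_0+1\}$. Let $\Phi$ be its flow, and put
$J_t(y)=\Phi_{t\varrho(y)}(y)$ for $0\le t\le1$. Then $J_1$ maps $Y$ into a
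compact set. The derivatives of $J$, and the parallel transport along its
paths, grow at most exponentially in $\varrho$. Hence $J_1^*$ maps
$\Omega^*(Y,E)$ to $\Omega^*_{mg}$, and the homotopy operator of $J$ preserves
$\Omega^*_{mg}$. So $\Omega^*_{mg}\subset\Omega^*(Y,E)$ is a quasi-isomorphism.

Now we argue as in \cite[Theorem 2.1]{Ol}, using Proposition \ref{onto}. A
closed form $\omega=\Delta\eta$ in $\Omega^*_{mg}$ is cohomologous to the closed
and coclosed form $\delta d\eta$. An exact form can be written as
$\omega=d\Delta\eta$ with $\eta\in\Omega^*_{mg}$. Then $\eta_0=\delta d\eta$
satisfies
$$d\eta_0=\omega\ ,\qquad\delta\eta_0=0\ ,\qquad\Delta\eta_0=\delta\omega\ .$$
It follows that the coclosed harmonic forms of moderate growth, and also the
forms of moderate growth annihilated by a power of $\Delta$, form
subcomplexes quasi-isomorphic to $\Omega^*_{mg}$. Since $G$ has rank one,
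$\cZ(\fg)$ acts locally finitely on both \cite[Subsection 7.3]{Ol}. It acts on
their cohomology by $\chi_F$. So we may pass to the components with
generalized infinitesimal character $\chi_F$, which are $\cA^*_{ch}$ and
$\cA^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counter}]
The group of the figure-eight knot is a lattice in $SO(1,3)_0$. Its commutator
subgroup $\Gamma$ is free of rank two. A meridian $t$ is parabolic, normalizes
$\Gamma$, and acts on $H^1(\Gamma,\R)$ with the eigenvalues $(3\pm\sqrt5)/2$.
Let $x:\Gamma\to\R$ be an eigenvector for the eigenvalue $\lambda>1$. Choose
$\gamma$ with $x(\gamma)\ne0$, and put $\gamma_k=t^k\gamma t^{-k}$. Then
$$x(\gamma_k)=\lambda^kx(\gamma)\ ,\qquad
d(o,\gamma_ko)\le2d(o,t^ko)+C\le4\log k+C\ .$$
If a closed form $\omega$ represents $x$, then its integral along the geodesic
from $o$ to $\gamma_ko$ is $x(\gamma_k)$. If $\omega$ had moderate growth, these
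integrals would grow at most polynomially in $k$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} M.~Bestvina and G.~Mess. The boundary of negatively curved
groups. \emph{J. Amer. Math. Soc.} 4 (1991).
\bibitem{BH} M.~Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive
Curvature}. Springer, 1999.
\bibitem{DR} N.~V.~Dang and G.~Rivi\`ere. Topology of Pollicott--Ruelle
resonant states. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 21 (2020).
\bibitem{DMS} B.~Delarue, D.~Monclair and A.~Sanders. Locally homogeneous
Axiom A flows I: projective Anosov subgroups and exponential mixing.
\emph{Geom. Funct. Anal.} 35 (2025).
\bibitem{DFG} S.~Dyatlov, F.~Faure and C.~Guillarmou. Power spectrum of the
geodesic flow on hyperbolic manifolds. \emph{Anal. PDE} 8 (2015).
\bibitem{Fr} J.~Franke. Harmonic analysis in weighted $L_2$-spaces.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 31 (1998).
\bibitem{GL} S.~Gou\"ezel and C.~Liverani. Banach spaces adapted to Anosov
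systems. \emph{Ergodic Theory Dynam. Systems} 26 (2006).
\bibitem{GLW} Y.~Guedes Bonthonneau, T.~Lefeuvre and T.~Weich. The spectrum of
Anosov representations. arXiv:2603.24519 (2026).
\bibitem{GW} O.~Guichard and A.~Wienhard. Anosov representations: domains of
discontinuity and applications. \emph{Invent. Math.} 190 (2012).
\bibitem{Ho} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential
Operators I, IV}. Springer, 1983, 1985.
\bibitem{KLP1} M.~Kapovich, B.~Leeb and J.~Porti. Anosov subgroups: dynamical
and geometric characterizations. \emph{Eur. J. Math.} 3 (2017).
\bibitem{KLP2} M.~Kapovich, B.~Leeb and J.~Porti. A Morse lemma for
quasigeodesics in symmetric spaces and euclidean buildings. \emph{Geom.
Topol.} 22 (2018).
\bibitem{KW} B.~K\"uster and T.~Weich. Pollicott--Ruelle resonant states and
Betti numbers. \emph{Comm. Math. Phys.} 378 (2020).
\bibitem{La} F.~Labourie. Anosov flows, surface groups and curves in
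projective space. \emph{Invent. Math.} 165 (2006).
\bibitem{Ma} R.~Mazzeo. Unique continuation at infinity and embedded
eigenvalues for asymptotically hyperbolic manifolds. \emph{Amer. J. Math.} 113
(1991).
\bibitem{Ol} M.~Olbrich. Cohomology of convex cocompact groups and invariant
distributions on limit sets. arXiv:math/0207301 (2002).
\bibitem{Zi} A.~Zimmer. Projective Anosov representations, convex cocompact
actions, and rigidity. \emph{J. Differential Geom.} 119 (2021).
\end{thebibliography}

\end{document}
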